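\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\def\om{\omega}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\te{\theta}
\def\es{\varnothing}
\def\cl#1{\overline{#1}}
\def\rs{{\upharpoonright}}
\def\dom{\operatorname{dom}}
\def\cB{\mathcal B}
\def\AP{\mathrm{AP}}
\def\term#1{{\it #1}}

\begin{document}

\begin{frontmatter}

\title{Perfect ordered spaces and the problems of Maurice, Heath and Nyikos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Relative to a supercompact cardinal, it is consistent that every first countable perfect monotonically normal space has a $\si$-closed-discrete dense subset.
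In the same model every perfect generalized ordered (GO) space has such a subset and embeds in a perfect linearly ordered space, every perfect GO space with a point-countable base is metrizable, and every perfect non-archimedean space is metrizable.
Thus the ZFC examples asked for by Maurice, Heath and Nyikos do not exist, unless supercompact cardinals are inconsistent.
Some large cardinal hypothesis is necessary: if $0^\#$ does not exist, then there is a perfect non-archimedean GO space with no $\si$-closed-discrete dense subset.
\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sec:intro}

A space is called \term{perfect} if each of its open subsets is an $F_\si$-set.
For linearly ordered topological spaces (LOTS) and their subspaces (GO spaces), the usual reason for being perfect is the presence of a $\si$-closed-discrete dense subset. A Souslin line is perfect and has no such subset, but Souslin lines cannot be produced in ZFC. This led to three problems, all of which go back to the 1970s or earlier (see \cite{vW,Bennett,QT,BL07}).
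\begin{itemize}
\item[] \term{Maurice's problem.} Is there in ZFC a perfect GO space with no $\si$-closed-discrete dense subset?
\item[] \term{Heath's problem.} Is there in ZFC a non-metrizable perfect GO space with a point-countable base?
\item[] \term{Nyikos's problem.} Is there in ZFC a non-metrizable perfect non-archimedean space?
\end{itemize}
Bennett and Lutzer \cite{BL07} single out the first of them as the main open problem in the theory of GO spaces.

A Souslin line yields examples of all three kinds. Qiao and Tall \cite{QT} proved that the problems of Maurice and Nyikos are equivalent, and GO spaces with a $\si$-closed-discrete dense subset are characterized in \cite{BHL}. Todor\v{c}evi\'c \cite{Tod81} showed that under Martin's axiom and the negation of the weak Kurepa hypothesis every perfect non-archimedean space \emph{of weight $\om_1$} is metrizable. Qiao \cite{Qiao} showed that $\mathrm{MA}+\neg\mathrm{CH}$ alone is not enough. We know of no earlier model in which the examples are excluded for all weights.

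Our starting point is the work of Lipin and Reznichenko \cite{LR} on the countability and metrizability properties that homogeneity and group operations impose on GO spaces and monotonically normal spaces. Their Theorem~4.4 implies in ZFC that a perfect LOTS which is a semitopological group is metrizable, because a perfect $P$-space is discrete. Homogeneity alone does not rule out Souslin-like behaviour, since under $\diamondsuit$ there are homogeneous Souslin lines \cite{DJ}. We show that this behaviour can consistently be ruled out with no assumption of homogeneity at all.

If ZFC is consistent with a supercompact cardinal, then it is consistent that every first countable perfect monotonically normal space has a $\si$-closed-discrete dense subset (Theorem~\ref{t:main}). In this model there is no example for any of the three problems, and every perfect GO space embeds in a perfect LOTS (Corollary~\ref{c:main}). The large cardinal cannot simply be dropped: if $0^\#$ does not exist, then there is an example for the problems of Maurice and Nyikos (Example~\ref{e:1}).

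The main tool is a tree whose edges are labelled by integers. In such a tree closed discrete sets correspond to sets with bounded labels, and the problems reduce to one statement: if all antichains of a labelled tree are $\si$-bounded, then so is the tree. Under Martin's axiom one disposes of a small example by making it metrizable, and this gives no information about large spaces. We do the opposite. We keep the example non-metrizable and make it non-perfect, by decomposing a large part of its tree into countably many antichains with a forcing that preserves all sets that are not $\si$-bounded. Since being perfect is hereditary, a supercompact cardinal then handles all cardinalities at once.

Several ingredients adapt known ideas. Trees of open sets were used for ordered spaces in \cite{QT} and for monotonically normal spaces in \cite{WZ,Gartside}. Proposition~\ref{p:records} is in the spirit of Todor\v{c}evi\'c's proof of the consistency of Rado's conjecture \cite{Tod83}. The iteration theorem follows Shelah's proof of the preservation of properness, as do the preservation theorems for unbounded families and for Souslin trees \cite{Goldstern,Miyamoto}. The pattern ``add a real, collapse, remove the branches, specialize'' is Baumgartner's \cite{Baum84}, and our specializing poset is that of \cite{BMR} with an additional kind of promise.

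Section~\ref{sec:defs} fixes the terminology. Section~\ref{sec:mn} reduces the topological problems to the statement about trees, and Section~\ref{sec:bounded} contains two combinatorial facts on labelled trees. Sections~\ref{sec:mild} and~\ref{sec:spec} develop the forcing, and Section~\ref{sec:main} proves the consistency theorem. Section~\ref{sec:qe} gives the example and some questions.

\section{Terminology and definitions}\label{sec:defs}

\subsection{Topological spaces}

All spaces are Hausdorff. A set is \term{discrete} if it is discrete as a subspace, and \term{$\si$-closed-discrete} if it is a countable union of closed discrete sets. A discrete set is open in its closure. Hence in a perfect space every discrete set is an $F_\si$-set, and so is $\si$-closed-discrete.

A space $X$ is \term{monotonically normal} if to each open set $U$ and each $x\in U$ one can assign an open set $g(x,U)$ with $x\in g(x,U)\subset U$ so that
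\begin{equation}\label{eq:mn}
g(x,U)\cap g(y,V)\neq\es\quad\text{implies}\quad x\in V\ \text{ or }\ y\in U .
\end{equation}
A space is \term{non-archimedean} if it has a base any two members of which are disjoint or comparable by inclusion. Such a space is monotonically normal (choose $g(x,U)$ from the base), and so is every GO space \cite[Theorem 5.21]{Gru}. In both classes a $G_\de$-point has countable character; for GO spaces see \cite[Proposition 3.5]{LR}. Thus perfect GO spaces and perfect non-archimedean spaces are first countable.

\subsection{Labelled trees}

A \term{tree} is a partially ordered set $T$ in which the predecessors of each element are well ordered. There is no restriction on its height. We write $T_\al$ for the $\al$th level and $T_{<\al}$ for the union of the earlier levels. An \term{antichain} is a set of pairwise incomparable nodes. An \term{initial chain} is a downward closed chain, possibly empty or bounded.

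A \term{labelled tree} is a tree $T$ together with functions
\[
f_t:\{u\in T: u<t\}\to\om\qquad(t\in T)
\]
such that $f_t\subset f_{t'}$ whenever $t<t'$. One may think of $f_t(u)$ as the label of the edge that leaves $u$ in the direction of $t$.

A set $E\subset T$ is \term{bounded by} $h:T\to\om$ if $f_t(u)\leq h(u)$ for all $t\in E$ and $u<t$. It is \term{bounded} if it is bounded by some $h$, and \term{$\si$-bounded} if it is a countable union of bounded sets. The downward closure of a bounded set is bounded. A node $t$ is \term{almost below} $h$ if $f_t(u)\leq h(u)$ for all but finitely many $u<t$. The set of nodes almost below a given $h$ is $\si$-bounded, as the functions $h+n$ show.

The \term{antichain principle} is the following statement.
\begin{itemize}
\item[$(\AP)$] If every antichain of a labelled tree $T$ is $\si$-bounded, then $T$ is $\si$-bounded.
\end{itemize}

\subsection{Forcing}

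For proper forcing and countable support iterations we refer to \cite{Abraham,Jech}. Stronger conditions are smaller. Besides the basic theory we use three known results.
\begin{itemize}
\item[(F1)] Let $(P_\al,\dot Q_\al)_{\al<\de}$ be a countable support iteration of proper posets and let $\al<\de$. Then in $V[G_\al]$ the quotient $P_\de/G_\al$ is equivalent to a countable support iteration of the remaining iterands \cite{Baum83,Goldstern}.
\item[(F2)] Let $W$ be obtained from $V$ by adding a Cohen real and then forcing with a $\si$-closed poset. Suppose that $b\in W$, $b\subset V$, and $b\cap a\in V$ for every $a\in V$ that is countable in $V$. Then $b\in V$ \cite[Lemma 13]{Hamkins}.
\item[(F3)] If $\ka$ is supercompact, then there is $F:\ka\to V_\ka$ such that for every set $x$ and every cardinal $\la$ some elementary embedding $j:V\to N$ with critical point $\ka$ satisfies $N^\la\subset N$ and $j(F)(\ka)=x$ \cite{Laver}.
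\end{itemize}

\section{Labelled trees in monotonically normal spaces}\label{sec:mn}

\begin{proposition}\label{p:tree}
Let $X$ be a nonempty first countable monotonically normal space. There are a labelled tree $T$ and an injection $t\mapsto x_t$ of $T$ onto a dense subset of $X$ such that, for $E\subset T$ and $X_E=\{x_t:t\in E\}$,
\begin{enumerate}
\item if $E$ is an antichain, then $X_E$ is discrete;
\item if $X_E$ is closed and discrete, then $E$ is bounded;
\item if $E$ is bounded, then $X_E$ is discrete.
\end{enumerate}
\end{proposition}

\begin{proof}
We build $T$ level by level. Each node $t$ receives an open set $U_t$, a point $x_t\in U_t$, and a decreasing open base $(B_t(k))_{k\in\om}$ at $x_t$ with $B_t(0)=U_t$. Put
\[
R_t(k)=B_t(k)\setminus\cl{B_t(k+1)}.
\]
These sets are open, pairwise disjoint, and miss $x_t$. Their union is dense in $U_t\setminus\{x_t\}$. Indeed, for a nonempty open $O\subset U_t\setminus\{x_t\}$ there is a largest $k$ with $O\subset\cl{B_t(k)}$. Then $O\setminus\cl{B_t(k+1)}$ is a nonempty open subset of $\cl{B_t(k)}$, so it meets $B_t(k)$.

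The level $T_0$ is a single node $t$ with $U_t=X$. The immediate successors $s$ of a node $t$ correspond to a maximal family of pairs $(x_s,U_s)$ such that the open sets $U_s$ are pairwise disjoint and
\[
x_s\in U_s\subset g(x_s,U_t)\cap R_t(k_s)\quad\text{for some }k_s\in\om .
\]
By maximality, the union of the $U_s$ is dense in $U_t\setminus\{x_t\}$. We put $f_{s'}(t)=k_s$ for all $s'\geq s$. At a limit level $\al$, consider each chain $b$ that meets all earlier levels. If $\bigcap_{u\in b}U_u$ has nonempty interior, we place one node $t$ above $b$, let $U_t$ be this interior, and choose any $x_t\in U_t$.

Incomparable nodes have disjoint open sets, and $x_u\notin U_t$ for $u<t$. Hence $t\mapsto x_t$ is injective, some level is empty, and (1) holds.

Let us prove that $X_T$ is dense. Put $O_\al=X\setminus\cl{X_{T_{<\al}}}$. It is enough to show by induction that every nonempty open subset of $O_\al$ meets $U_t$ for some $t\in T_\al$, for then $O_\al=\es$ when $T_\al=\es$. The case $\al=0$ and the successor step are immediate from the construction. Let $\al$ be a limit ordinal. We first check that
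\begin{equation}\label{eq:in}
\text{if $y\in O_\al$, $t\in T_{<\al}$ and $g(y,O_\al)\cap U_t\neq\es$, then $y\in U_t$.}
\end{equation}
The open set $g(y,O_\al)$ misses $x_t$, so it meets $U_s\subset g(x_s,U_t)$ for some immediate successor $s$ of $t$. Since $s\in T_{<\al}$, we have $x_s\notin O_\al$, and \eqref{eq:mn} gives $y\in U_t$.

Let $\be<\al$. By the induction hypothesis and \eqref{eq:in}, each $y\in O_\al$ lies in $U_t$ for a unique node $t=t_\be(y)$ of $T_\be$. If $y'\in g(y,O_\al)$, then $g(y,O_\al)$ meets $U_{t_\be(y')}$, so $t_\be(y')=t_\be(y)$ by \eqref{eq:in}. Thus $g(y,O_\al)\subset\bigcap_{\be<\al}U_{t_\be(y)}$. The nodes $t_\be(y)$ form a chain, and therefore $y\in U_t$ for some $t\in T_\al$. This completes the induction.

Let us prove (2). For each $u\in T$ choose $h(u)$ so that $B_u(h(u))$ contains no point of $X_E$ other than $x_u$. If $u<t\in E$, then $x_t\in B_u(f_t(u))$, and hence $f_t(u)<h(u)$.

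Let us prove (3). Let $E$ be bounded by $h$, and let $u,t\in E$ be distinct. If $t>u$, then $x_t\in R_u(k)$ for some $k\leq h(u)$. Otherwise $x_t\notin U_u$. In both cases $x_t\notin B_u(h(u)+1)$.
\end{proof}

\begin{theorem}\label{t:ap}
Assume $\AP$. Then every first countable perfect monotonically normal space has a $\si$-closed-discrete dense subset.
\end{theorem}

\begin{proof}
Take $T$ as in Proposition~\ref{p:tree}. If $A$ is an antichain, then $X_A$ is discrete and hence $\si$-closed-discrete, so $A$ is $\si$-bounded by (2). By $\AP$, the tree $T$ is $\si$-bounded. By (3), the dense set $X_T$ is a countable union of discrete sets, and each of them is $\si$-closed-discrete.
\end{proof}

That (2)--(4) below follow from the existence of a $\si$-closed-discrete dense subset is known \cite{QT,BL84,Shi}. We include the short proofs for (2) and (3).

\begin{cor}\label{c:ap}
Assume $\AP$. Then
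\begin{enumerate}
\item every perfect GO space has a $\si$-closed-discrete dense subset;
\item every perfect non-archimedean space is metrizable;
\item every perfect GO space with a point-countable base is metrizable;
\item every perfect GO space embeds in a perfect LOTS.
\end{enumerate}
\end{cor}

\begin{proof}
All these spaces are first countable and monotonically normal. So by Theorem~\ref{t:ap} each of them has a dense set $\bigcup_nD_n$, where $D_0\subset D_1\subset\dots$ are closed and discrete. This gives (1). Item (4) follows from (1) and Shi's theorem \cite{Shi} that a perfect GO space with such a dense set embeds in a perfect LOTS.

For (2) and (3) it suffices to find a $\si$-disjoint base. Indeed, let $\mathcal V$ be a disjoint open family in a perfect normal space. Write $\bigcup\mathcal V=\bigcup_kO_k$ with $O_k$ open and $\cl{O_k}\subset\bigcup\mathcal V$. Then each family $\{V\cap O_k:V\in\mathcal V\}$ is discrete. So a $\si$-disjoint base yields a $\si$-discrete one, and Bing's metrization theorem applies.

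Let us prove (2). Let $\cB$ be a base whose members are pairwise disjoint or comparable. Let $W_n(x)$ be the union of all $B\in\cB$ with $x\in B$ and $|B\cap D_n|\leq1$. For fixed $n$ the sets $W_n(x)$ form an open partition of the space. If $x$ is not isolated and $x\in B\in\cB$, then $|B\cap D_n|\geq2$ for some $n$, and then $W_n(x)\subset B$. These partitions and the open singletons form a $\si$-disjoint base.

Let us prove (3). Passing to convex components, take a point-countable base $\cB$ of convex sets. Perfect GO spaces are hereditarily paracompact \cite{Lutzer}. Hence $X\setminus D_n$ has a $\si$-disjoint open cover $\mathcal V_n$ such that each $V\in\mathcal V_n$ lies in a convex component of $X\setminus D_n$ and has a lower bound $p_V$ and an upper bound $q_V$ in that component. The family
\[
\{V\cap B: n\in\om,\ V\in\mathcal V_n,\ B\in\cB,\ B\cap\{p_V,q_V\}\neq\es\}
\]
is $\si$-disjoint. It contains a base at each $x\notin\bigcup_nD_n$: if $x\in B\in\cB$, $B$ meets $D_n$, and $x\in V\in\mathcal V_n$, then $B$ contains $p_V$ or $q_V$ by convexity. Finally, the points of $D_n$ have pairwise disjoint neighbourhoods, inside which we choose countable local bases.
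\end{proof}

\section{Bounded subsets of labelled trees}\label{sec:bounded}

Let $M$ be a countable elementary submodel of some $H(\te)$, let $I\in M$, and let $f$ be a function from a subset of $I$ to $\om$. We do not assume that $f\in M$. We say that $f$ \term{escapes $M$ on $I$} if for every $h:I\to\om$ in $M$ there is $u\in M\cap\dom f$ with $f(u)>h(u)$.

The witness $u$ is required to lie in $M$. The next proposition says that in a tree, of any height, this requirement can be met.

\begin{proposition}\label{p:records}
Let $T$ be a labelled tree, and suppose that $E\subset T$ is not $\si$-bounded. Let $\te$ be a regular uncountable cardinal with $T\in H(\te)$, and let $z\in H(\te)$. Then there are a countable $M\prec H(\te)$ with $T,z\in M$ and a node $t\in E$ such that $f_t$ escapes $M$ on $T$.
\end{proposition}

\begin{proof}
Fix Skolem functions for $H(\te)$. For a finite set $s\subset T$ let $M_s$ be the Skolem hull of $s\cup\{T,z\}$, and let $(h_{s,i})_{i\in\om}$ list the functions $T\to\om$ that belong to $M_s$. Define $h:T\to\om$ by recursion on the levels. Given $h$ below $t$, let
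\[
\rho(t)=\{u<t: f_t(u)>h(u)\}.
\]
If $\rho(t)$ is infinite, put $h(t)=0$. Otherwise put
\[
h(t)=\max\{h_{s,i}(t): s\subset\rho(t),\ i\leq|\rho(t)|\}.
\]

Since $E$ is not $\si$-bounded, some $t\in E$ is not almost below $h$, that is, $\rho(t)$ is infinite. Let $u_0<u_1<\cdots$ be the first $\om$ elements of $\rho(t)$, and put $s_n=\{u_0,\dots,u_{n-1}\}$. As $f_{u_n}\subset f_t$, we have $\rho(u_n)=s_n$. The set $M=\bigcup_nM_{s_n}$ is a countable elementary submodel containing $T$, $z$ and all $u_n$. Every function $T\to\om$ in $M$ is $h_{s_m,i}$ for some $m$ and $i$. For $n\geq\max\{m,i\}$ we get
\[
f_t(u_n)>h(u_n)\geq h_{s_m,i}(u_n).
\]
Thus $f_t$ escapes $M$ on $T$.
\end{proof}

\begin{proposition}\label{p:chains}
Let a labelled tree $T$ be the union of initial chains $b_\al$, $\al<\om_1$. There is $S\subset T$ such that
\begin{enumerate}
\item $S\cap b_\ga$ is countable for every $\ga<\om_1$;
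\item if $S$ is a $\si$-bounded subset of $T$, then $T$ is $\si$-bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $C_\al=b_\al\setminus\bigcup_{\be<\al}b_\be$. The sets $C_\al$ are disjoint and cover $T$, and $C_\al$ is a final segment of $b_\al$. Let $S=\{\min C_\al:C_\al\neq\es\}$. Since $b_\ga$ meets $C_\al$ only for $\al\leq\ga$, item (1) holds.

Define $e:T\to\om$ as follows. If $u\in C_\al$ and there is $t\in C_\al$ above $u$, put $e(u)=f_t(u)$; this does not depend on $t$, because $C_\al$ is a chain. Otherwise put $e(u)=0$. Suppose that $D\subset S$ is bounded by $h$. Let $s=\min C_\al\in D$, $t\in C_\al$ and $u<t$. Either $u<s$ and $f_t(u)=f_s(u)\leq h(u)$, or $u\in C_\al$ and $f_t(u)=e(u)$. Hence $\bigcup\{C_\al:\min C_\al\in D\}$ is bounded by $\max\{h,e\}$. This proves (2).
\end{proof}

\section{Forcing that preserves escaping functions}\label{sec:mild}

Call a poset $P$ \term{mild} if the following holds for all sufficiently large regular $\te$. Whenever $M\prec H(\te)$ is countable, $P,I\in M$, $p\in P\cap M$, and $f$ escapes $M$ on $I$, there is an $(M,P)$-generic condition $q\leq p$ which forces that $f$ escapes $M[\dot G]$ on $I$.

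For every countable $M$ some function escapes $M$ on $\om$, so mild posets are proper. In what follows, a name for a function $I\to\om$ is always forced to be one by the trivial condition. Every function $I\to\om$ in $M[G]$ has such a name in $M$.

\begin{proposition}\label{p:pres}
If a subset $E$ of a labelled tree $T$ is not $\si$-bounded, then it is not $\si$-bounded in any extension by a mild poset.
\end{proposition}

\begin{proof}
Suppose that $P$ is mild and $p\in P$ forces that $E$ is $\si$-bounded. By Proposition~\ref{p:records}, for a large $\te$ there are a countable $M\prec H(\te)$ containing $T,E,P,p$ and a node $t\in E$ such that $f_t$ escapes $M$ on $T$. Choose a generic filter $G\ni p$ such that $f_t$ escapes $M[G]$ on $T$. Since $M[G]\prec H(\te)^{V[G]}$, it contains a sequence of functions $h_n:T\to\om$ witnessing that $E$ is $\si$-bounded. Each $h_n$ belongs to $M[G]$, and one of them bounds $f_t$. This is a contradiction.
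\end{proof}

\begin{proposition}\label{p:closed}
Cohen forcing and all $\si$-closed posets are mild.
\end{proposition}

\begin{proof}
Let $P$ be any poset in $M$, and let $f$ escape $M$ on $I$. Suppose that $p\in P\cap M$ and that $\dot h\in M$ is a name for a function $I\to\om$. In $M$ choose a function $u\mapsto(p_u,h(u))$ on $I$ such that $p_u\leq p$ and $p_u\Vdash\dot h(u)=h(u)$. There is $u\in M\cap\dom f$ with $f(u)>h(u)$. Then $p_u\in M$, and $p_u$ forces $f(u)>\dot h(u)$.

If $P$ is Cohen forcing, then $P\subset M$, so the conditions obtained in this way are dense. Hence every condition is as required. If $P$ is $\si$-closed, build a decreasing sequence in $P\cap M$ below the given condition that meets every dense open set in $M$ and treats every $\dot h\in M$ as above. Any lower bound is as required.
\end{proof}

\begin{theorem}\label{t:iter}
A countable support iteration of mild posets is mild.
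\end{theorem}

\begin{proof}
Let $(P_\al,\dot Q_\al)_{\al<\de}$ be the iteration, with limit $P_\de$. Let $\te$ be large enough for $P_\de$ and for all the iterands. Let $M\prec H(\te)$ be countable and contain the iteration and $I$, and let $f$ escape $M$ on $I$. For $\al\in M$, call $q\in P_\al$ \term{good} if $q$ is $(M,P_\al)$-generic and forces that $f$ escapes $M[\dot G_\al]$ on $I$. We prove the following by induction on $\be\in M\cap(\de+1)$.
\begin{itemize}
\item[$(*)_\be$] Let $\al\in M$, $\al\leq\be$, let $q\in P_\al$ be good, and let $\dot p$ be a $P_\al$-name such that $q$ forces $\dot p\in P_\be\cap M$ and $\dot p\rs\al\in\dot G_\al$. Then there is a good $r\in P_\be$ with $r\rs\al=q$ which forces $\dot p\in\dot G_\be$.
\end{itemize}
The theorem is the case $\al=0$, $\be=\de$. The case $\al=\be$ is trivial.

Let $\be=\ga+1$. By $(*)_\ga$ we may assume that $\al=\ga$. If $q\in G_\ga$, then $M[G_\ga]$ is a countable elementary submodel of $H(\te)^{V[G_\ga]}$ which contains $Q_\ga$ and $p(\ga)$, and $f$ escapes it on $I$. Let $r(\ga)$ name an extension of $p(\ga)$ given by the mildness of $Q_\ga$.

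Let $\be$ be a limit ordinal. Take an increasing sequence $\al=\al_0<\al_1<\cdots$ cofinal in $M\cap\be$. Let $(D_n)_{n\in\om}$ list the dense open subsets of $P_\be$ in $M$, and let $(\dot h_n)_{n\in\om}$ list the $P_\be$-names in $M$ for functions $I\to\om$. Put $q_0=q$ and $\dot p_{-1}=\dot p$. We construct good conditions $q_n\in P_{\al_n}$ with $q_{n+1}\rs\al_n=q_n$, and $P_{\al_n}$-names $\dot p_n$, such that $q_n$ forces:
\begin{enumerate}
\item[(a)] $\dot p_n\in D_n\cap M$, $\dot p_n\leq\dot p_{n-1}$ and $\dot p_n\rs\al_n\in\dot G_{\al_n}$;
\item[(b)] for some $u\in M\cap\dom f$, the condition $\dot p_n$ forces over $V$ that $f(u)>\dot h_n(u)$.
\end{enumerate}
Suppose that $q_n$ is good and forces $\dot p_{n-1}\in P_\be\cap M$ and $\dot p_{n-1}\rs\al_n\in\dot G_{\al_n}$. Let $G_{\al_n}\ni q_n$ be generic, and let $p$ be the value of $\dot p_{n-1}$. For each $u\in I$, the restrictions to $\al_n$ of those extensions of $p$ which lie in $D_n$ and decide $\dot h_n(u)$ are dense below $p\rs\al_n$. So in $V[G_{\al_n}]$ there is a function $u\mapsto(p^u,h(u))$ on $I$ with
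\[
p^u\leq p,\qquad p^u\in D_n,\qquad p^u\rs\al_n\in G_{\al_n},\qquad p^u\Vdash\dot h_n(u)=h(u).
\]
By elementarity there is such a function in $M[G_{\al_n}]$. Since $q_n$ is good, there is $u\in M[G_{\al_n}]\cap\dom f$ with $f(u)>h(u)$. Both $u$ and $p^u$ lie in $M[G_{\al_n}]\cap V=M$. Let $\dot p_n$ name such a condition $p^u$. Now apply $(*)_{\al_{n+1}}$ to $q_n$ and $\dot p_n\rs\al_{n+1}$ to obtain $q_{n+1}$.

Let $r=\bigcup_nq_n$, extended trivially to $\be$. The support of a condition in $M$ is contained in $M$. Therefore, exactly as in the proof that properness is preserved \cite[Lemma 31.17]{Jech}, $r$ forces $\dot p_n\in\dot G_\be$ for all $n$. By (a), $r$ is $(M,P_\be)$-generic and forces $\dot p\in\dot G_\be$. By (b), it is good.
\end{proof}

\section{Adding an antichain that is not $\si$-bounded}\label{sec:spec}

Let $S$ be a tree all of whose chains are countable. A \term{promise} is a pair $(b,n)$, where $b$ is an initial chain of $S$ and $n\in\om$. A partial function $a$ from $S$ to $\om$ \term{keeps} this promise if $a(s)\neq n$ for all $s\in b\cap\dom a$.

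Let $Q(S)$ consist of the pairs $p=(a_p,B_p)$ such that
\begin{itemize}
\item $a_p$ is a finite partial function from $S$ to $\om$ that takes different values at distinct comparable nodes;
\item $B_p$ is a finite set of promises, all kept by $a_p$.
\end{itemize}
Put $p\leq q$ if $a_p\supset a_q$ and $B_p\supset B_q$. Any node can be added to $\dom a_p$ with a value not yet mentioned in $p$. Hence $Q(S)$ forces that $S$ is a countable union of antichains.

Without the promises this is the poset of \cite{BMR}. The promises make possible the compactness argument in the next proof.

\begin{proposition}\label{p:spec}
The poset $Q(S)$ is mild.
\end{proposition}

\begin{proof}
Let $M\prec H(\te)$ be countable with $Q(S),I\in M$, and let $f$ escape $M$ on $I$. Then $S\in M$, as $S$ is definable from $Q(S)$. Every chain of $S$ that belongs to $M$ is countable, and hence is a subset of $M$. We show that the trivial condition is $(M,Q(S))$-generic and forces that $f$ escapes $M[\dot G]$ on $I$.

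Fix any $r\in Q(S)$, and put $r_0=(a_r\rs M,\ B_r\cap M)$. Then $r_0\in M$. Let $(b_1,n_1),\dots,(b_k,n_k)$ list the promises in $B_r\setminus M$ together with the promises
\[
\bigl(\{s'\in S:s'<s\},\ a_r(s)\bigr),\qquad s\in\dom a_r\setminus M .
\]
The function $a_{r_0}$ keeps all of them. We claim that
\begin{equation}\label{eq:comp}
\text{if $p\in M$, $p\leq r_0$ and $a_p$ keeps all $(b_i,n_i)$, then $p$ is compatible with $r$.}
\end{equation}
Indeed, $a_p\cup a_r$ is a function, because $\dom a_p\subset M$ and $a_p\supset a_r\rs M$. The function $a_p$ keeps every promise in $B_r$. Let $s\in\dom a_r\setminus M$. The chains occurring in $B_p$ are subsets of $M$, so they do not contain $s$. For the same reason $s$ is not below any node of $\dom a_p$. No node of $\dom a_p$ below $s$ has the value $a_r(s)$, by the choice of the $(b_i,n_i)$. Thus $(a_p\cup a_r,B_p\cup B_r)$ is a condition, and \eqref{eq:comp} follows.

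The initial chains of $S$ form a closed subset of the compact space $2^S$. Let $K$ be the set of all $k$-tuples $(c_1,\dots,c_k)$ of initial chains such that $a_{r_0}$ keeps every $(c_i,n_i)$. Then $K$ is compact, and $(b_1,\dots,b_k)\in K$. Also $K\in M$, since it is defined from $S$, $r_0$ and the integers $n_i$.

Let $D\subset Q(S)$ be dense. For each $(c_1,\dots,c_k)\in K$ we can add the promises $(c_i,n_i)$ to $r_0$ and extend the result to some $p\in D$. The set of tuples in $K$ for which $a_p$ keeps the corresponding promises is then an open neighbourhood of $(c_1,\dots,c_k)$, because $a_p$ is finite. By compactness there is a finite set $L(D)\subset D$ of extensions of $r_0$ such that
\begin{equation}\label{eq:fin}
\text{for each $(c_1,\dots,c_k)\in K$ there is $p\in L(D)$ such that $a_p$ keeps all $(c_i,n_i)$.}
\end{equation}
If $D\in M$, then $L(D)$ can be chosen in $M$, and then $L(D)\subset M$. By \eqref{eq:comp} and \eqref{eq:fin}, some member of $L(D)$ is compatible with $r$. As $r$ was arbitrary, the trivial condition is $(M,Q(S))$-generic.

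Now let $\dot h\in M$ be a name for a function $I\to\om$. For $u\in I$ let $D_u$ be the set of conditions that decide $\dot h(u)$. Choose in $M$ a function $u\mapsto L(D_u)$, and let $h(u)$ be the largest of the finitely many values that members of $L(D_u)$ give to $\dot h(u)$. Then $h\in M$, so $f(u)>h(u)$ for some $u\in M\cap\dom f$. We have $L(D_u)\subset M$, so some $p\in L(D_u)$ is compatible with $r$. A common extension of $p$ and $r$ forces $\dot h(u)\leq h(u)<f(u)$. Since $r$ and $\dot h$ were arbitrary, the proof is complete.
\end{proof}

\begin{theorem}\label{t:step}
For every labelled tree $T$ there is a mild poset $R(T)$ with the following property: if $T$ is not $\si$-bounded, then $R(T)$ forces that some antichain of $T$ is not $\si$-bounded. If $\ka$ is inaccessible and $T\in V_\ka$, then we can take $R(T)\in V_\ka$.
\end{theorem}

\begin{proof}
Let $\mathcal C$ be the set of all initial chains of $T$ in $V$. First add a Cohen real, and then collapse $|\mathcal C|+\om_1$ to $\om_1$ with countable conditions. Call the extension $W$.

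Suppose that $b\in W$ is an initial chain of $T$ of uncountable cofinality. If $a\in V$ is countable, then $b\cap a$ has an upper bound $t\in b$, so
\[
b\cap a=\{u\in a\cap T:u\leq t\}\in V .
\]
By (F2), $b\in\mathcal C$.

In $W$ write $\mathcal C=\{b_\al:\al<\om_1\}$, and take $S\subset T$ from Proposition~\ref{p:chains}. All chains of $S$ are countable. Otherwise $S$ would contain a chain of order type $\om_1$, whose downward closure in $T$ would be some $b_\ga$, contrary to Proposition~\ref{p:chains}(1). As the third step, force with $Q(S)$, where $S$ has the order inherited from $T$. Let $R(T)$ be this three-step iteration. It is mild by Propositions~\ref{p:closed} and~\ref{p:spec} and Theorem~\ref{t:iter}, and the assertion about $V_\ka$ is clear.

Suppose that $T$ is not $\si$-bounded in $V$. By Proposition~\ref{p:pres}, it is not $\si$-bounded in $W$. By Proposition~\ref{p:chains}(2), neither is its subset $S$. By Proposition~\ref{p:pres} again, $S$ is not a $\si$-bounded subset of $T$ in the final extension. There $S$ is a countable union of antichains, so one of these is not $\si$-bounded.
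\end{proof}

\section{The consistency theorem}\label{sec:main}

\begin{theorem}\label{t:main}
If there is a supercompact cardinal, then $\AP$ holds in some proper forcing extension. In this extension every first countable perfect monotonically normal space has a $\si$-closed-discrete dense subset.
\end{theorem}

\begin{proof}
The second assertion follows from the first and Theorem~\ref{t:ap}.

Let $\ka$ be supercompact, and let $F$ be as in (F3). Define a countable support iteration $(P_\al,\dot Q_\al)_{\al<\ka}$. If $F(\al)$ is a $P_\al$-name for a labelled tree, let $\dot Q_\al$ name the poset $R(F(\al))$ of Theorem~\ref{t:step}. Otherwise let $\dot Q_\al$ be trivial. By induction $P_\al\in V_\ka$ for all $\al<\ka$. By Theorem~\ref{t:iter}, $P_\ka$ is proper. Let $G$ be $P_\ka$-generic.

Suppose that in $V[G]$ there is a labelled tree $T$ which is not $\si$-bounded, although all its antichains are. We may assume that the underlying set of $T$ is a cardinal $\la$. Let $\dot T$ be a name for a labelled tree whose value is $T$. Choose $j:V\to N$ with critical point $\ka$ such that $j(F)(\ka)=\dot T$ and $N$ is closed under sequences of length $\ka+\la$.

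In $N$, the poset $j(P_\ka)$ is a countable support iteration of mild posets. Its first $\ka$ stages form $P_\ka$, and its next iterand is $R(\dot T)$ as computed in $N$. Let $H$ be generic over $V[G]$ for $j(P_\ka)/G$. Every condition of $P_\ka$ has support bounded in $\ka$ and is fixed by $j$. Hence $j$ extends to an elementary embedding
\[
j:V[G]\to N[G][H].
\]

We have $T\in N[G]\subset V[G]$, so $T$ is not $\si$-bounded in $N[G]$. By Theorem~\ref{t:step}, stage $\ka$ of the iteration adds an antichain $A$ of $T$ that is not $\si$-bounded. The rest of the iteration is mild by (F1) and Theorem~\ref{t:iter}. By Proposition~\ref{p:pres}, $A$ is not $\si$-bounded in $N[G][H]$.

On the other hand, $j\rs\la\in N$. So $j[A]$ belongs to $N[G][H]$, and it is an antichain of $j(T)$. By elementarity, all antichains of $j(T)$ are $\si$-bounded in $N[G][H]$. Let $(h_n)_{n\in\om}\in N[G][H]$ witness this for $j[A]$. The map $j\rs\la$ preserves the order and the labels. Hence the functions $h_n\circ(j\rs\la)$ witness in $N[G][H]$ that $A$ is a $\si$-bounded subset of $T$. This contradiction proves $\AP$ in $V[G]$.
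\end{proof}

Theorem~\ref{t:main} and Corollary~\ref{c:ap} give the solution of the three problems.

\begin{cor}\label{c:main}
If ZFC is consistent with the existence of a supercompact cardinal, then it is consistent with the conjunction of the following statements.
\begin{enumerate}
\item Every perfect GO space has a $\si$-closed-discrete dense subset.
\item Every perfect non-archimedean space is metrizable.
\item Every perfect GO space with a point-countable base is metrizable.
\item Every perfect GO space embeds in a perfect LOTS.
\end{enumerate}
\end{cor}

Each of (1)--(3) fails if there is a Souslin line. So under the same hypothesis each of them is independent of ZFC.

\section{Examples and questions}\label{sec:qe}

The following example shows that statements (1) and (2) of Corollary~\ref{c:main} have large cardinal strength. It is Jensen's construction of a higher Souslin tree (see \cite{Devlin}) with some extra bookkeeping.

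\begin{example}\label{e:1}
If $0^\#$ does not exist, then there is a perfect non-archimedean GO space with no $\si$-closed-discrete dense subset. In particular, it is not metrizable.
\end{example}

\begin{proof}
Let $\la=\beth_{\om_1}$ and $\ka=\la^+$. By Jensen's covering theorem, $2^\la=\ka$ and $\square_\la$ holds. It follows \cite{Devlin} that there are a stationary set $Z\subset\ka$ of ordinals of cofinality $\om$ and clubs $C_\al\subset\al$, for limit $\al<\ka$, such that $C_\ga=C_\al\cap\ga$ and $\ga\notin Z$ whenever $\ga<\al$ is a limit point of $C_\al$. Moreover, $\diamondsuit(Z)$ holds \cite{Shelah}.

We build a downward closed tree $T\subset\om^{<\ka}$ with levels of size at most $\la$, labelled by $f_t(t\rs\xi)=t(\xi)$. Each level is well ordered as soon as it is built. As usual, $\diamondsuit(Z)$ supplies sets $A_\al\subset T_{<\al}$ such that every $A\subset T$ satisfies $A\cap T_{<\al}=A_\al$ for stationarily many $\al\in Z$. Together with $T_\al$ we define $h_\al:T_{<\al}\to\om$ so that
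\begin{enumerate}
\item[(a)] every node of $T_\al$ is almost below $h_\al$;
\item[(b)] every $x\in T_{<\al}$ has an extension $y\in T_\al$ with $f_y(u)\leq h_\al(u)$ whenever $x\leq u<y$.
\end{enumerate}
Let $T_0=\{\es\}$. Let $T_{\al+1}=\{t^\frown k:t\in T_\al,\ k\in\om\}$, and let $h_{\al+1}$ extend $h_\al$ by zero.

Let $\al$ be a limit ordinal. For $u\in T_{<\al}$ put $g_\al(u)=h_\ga(u)$, where $\ga$ is the least element of $C_\al$ above the level of $u$. Given $x\in T_{<\al}$, climb from $x$ through the levels in $C_\al$ above it. Pass to the next such level by the least extension given by (b), and take unions at limit points. Call the resulting function $b^\al_x\in\om^\al$.

Suppose that $\al\notin Z$, or that $A_\al$ is not a maximal antichain of $T_{<\al}$. Then we put $T_\al=\{b^\al_x:x\in T_{<\al}\}$ and $h_\al=g_\al$. This case applies at every limit point $\ga$ of any $C_\al$. The union taken at such a $\ga$ is $b^\ga_x\in T_\ga$, so the climb never stops. Also $h_\ga=g_\al\rs T_{<\ga}$. Induction on $\ga\in C_\al$, using (a), now shows that every node of $T_\ga$ is almost below $g_\al$. Hence so is every $x\in T_{<\al}$. From $x$ onwards the labels of $b^\al_x$ are bounded by $g_\al$. So $b^\al_x$ is almost below $g_\al$, and (a) and (b) hold.

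In the remaining case let $T_\al$ consist of those $b^\al_x$ for which $x$ extends a member of $A_\al$. For $u\in T_{<\al}$ let $y(u)$ be the least node of $T_\al$ above $u$, and put $h_\al(u)=\max\{g_\al(u),f_{y(u)}(u)\}$. Then (a) holds. If $x\leq u<y(x)$, then $y(u)=y(x)$, which gives (b).

By (a) and (b), each $T_{<\al}$ is $\si$-bounded. If $A$ is a maximal antichain of $T$, then for some $\al\in Z$ the set $A\cap T_{<\al}=A_\al$ is a maximal antichain of $T_{<\al}$, and then $A=A_\al$. So every antichain lies in some $T_{<\al}$ and is $\si$-bounded.

The tree $T$ is not $\si$-bounded. Indeed, let $E$ be bounded by $h$. No member of $E$ extends a node of the form $u^\frown(h(u)+1)$. Some maximal antichain of $T$ consists of nodes that have no extension in $E$. It lies in some $T_{<\al}$, and then $E\subset T_{<\al}$.

Give $T$ the topology with the base
\[
N(u,k)=\{u\}\cup\{t>u:f_t(u)\geq k\},\qquad u\in T,\ k\in\om .
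\]
It is Hausdorff, and any two basic sets are disjoint or comparable. The basic sets are convex in the lexicographic order that places each node after all its extensions, so $T$ is a GO space. Closed discrete sets are bounded, and the downward closure of a dense set is $T$. Hence no dense set is $\si$-closed-discrete.

Finally, an open set $O$ is the disjoint union of the maximal basic sets it contains, say $N(u,k_u)$ for $u\in Y$. The nodes $u^\frown k_u$ form an antichain, so $Y$ is $\si$-bounded. Let $Y'\subset Y$ be bounded by $h$, and put $O'=\bigcup_{u\in Y'}N(u,k_u)$. If $v\notin O'$, then $N(v,h(v)+1)$ contains no point of $Y'$, and so it misses $O'$. Thus $O'$ is closed, and $O$ is an $F_\si$-set.
\end{proof}

\begin{question}
What is the exact consistency strength of the statement that every perfect GO space has a $\si$-closed-discrete dense subset?
\end{question}

The iteration in Theorem~\ref{t:main} adds many Cohen reals.

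\begin{question}
Is $\AP$ consistent with the continuum hypothesis?
\end{question}

First countability was used in Proposition~\ref{p:tree} to label the tree by integers.

\begin{question}
Is there in ZFC a perfect monotonically normal space with no $\si$-closed-discrete dense subset?
\end{question}

\begin{question}
Suppose that some perfect GO space has no $\si$-closed-discrete dense subset. Is there a homogeneous LOTS with the same two properties?
\end{question}

\end{document}
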